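\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Smooth actions of lattices in $\SL_n(\R)$ on closed $n$-manifolds}
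\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to finite index, the $C^\infty$-actions of lattices in $\SL_n(\R)$ on closed manifolds of dimension $n\ge7$. No invariant measure, hyperbolicity or analyticity is assumed. Every such action either extends to $\SL_n(\R)$ or is glued from affine actions on tori and pieces on which $\SL_n(\R)$ acts. This proves the virtual form of a conjecture of Fisher and Melnick in these dimensions. In particular, on exotic spheres and exotic tori of dimension $n\ge 7$ all these lattices act through finite groups.
\end{abstract}

\maketitle

\tableofcontents

A lattice $\Gamma$ in $G=\SL_n(\R)$, $n\ge3$, has no infinite smooth actions on closed manifolds of dimension less than $n-1$ \cite{BFH1,BFH2}, and in dimension $n-1$ it has essentially only the projective ones \cite{BRW2}. Dimension $n$ is the first with a wealth of examples. One may restrict an action of $G$, and these come in infinite-dimensional families. If $\Gamma\le\SL_n(\Z)$, one may act on the torus $T^n$. One may also combine the two, by blowing up fixed points in tori and attaching manifolds on which $G$ acts \cite{KL,FMe}. This raises two questions.
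\begin{enumerate}[leftmargin=0.9cm]
\item[(C)] \emph{Does every smooth action of $\Gamma$ on a closed $n$-manifold arise in this way, up to finite index?}
\item[(E)] \emph{Can $\Gamma$ act smoothly, with infinite image, on an exotic $n$-sphere or $n$-torus?}
\end{enumerate}
Fisher and Melnick conjectured a positive answer to (C) \cite[Conjecture 3.6]{FMe}. For tori and $\Gamma=\SL_n(\Z)$, Question (E) was studied by Bustamante, Krannich, Kupers and Tshishiku \cite{BKKT}. They exclude many exotic tori by means of mapping class groups, and they show that this obstruction vanishes for many others. This work answers both questions for all $n\ge7$.

\subsection*{The classification}
Let $\Gamma\le\SL_n(\Z)$ have finite index. There are two kinds of building blocks.
\begin{itemize}[leftmargin=0.8cm]
\item A \emph{torus piece} is $T^n$ or $T^n/{\pm1}$, with an affine action of $\Gamma$ whose linear part is the inclusion, and with finitely many marked fixed points, among them all singular points.
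\item A \emph{$G$-piece} is a connected $n$-manifold with a smooth $G$-action and finitely many ends, each of which is the end at infinity of an open orbit $\R^n\setminus0$ or $(\R^n\setminus0)/{\pm1}$.
\end{itemize}
Take finitely many pieces and a matching of the marked points with ends of the same kind. Delete the marked points, cut the orbit at each end down to a small punctured ball, and identify this ball with the punctured ball around the matching marked point. The result is a closed manifold with a smooth $\Gamma$-action, which we call \emph{glued}. The $G$-pieces account for the discs, tubes and blow-ups of \cite[Section 3.2]{FMe} and for their antipodal quotients.

\begin{bigthm}\label{thm:A}
Let $n\ge7$ and let a lattice $\Gamma<\SL_n(\R)$ act by $C^\infty$-diffeomorphisms on a closed connected $n$-manifold $M$. Then $\Gamma$ has a subgroup $\Gamma'$ of finite index such that
\begin{enumerate}
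\item the action of $\Gamma'$ is the restriction of a smooth action of $\SL_n(\R)$ on $M$, or
\item an automorphism of $\SL_n(\R)$ takes $\Gamma'$ to a subgroup of finite index in $\SL_n(\Z)$, and the action of $\Gamma'$ is smoothly conjugate to a glued action.
\end{enumerate}
\end{bigthm}

The actions in (i), which include the trivial one, are classified in \cite{FMe}. Theorem \ref{thm:A} determines the smooth structure of $M$, so it also settles (E).

\begin{bigcor}\label{cor:B}
Let $M$ be an exotic sphere or an exotic torus of dimension $n\ge7$. Then every homomorphism from a lattice in $\SL_n(\R)$ to $\mathrm{Diff}(M)$ has finite image.
\end{bigcor}

\begin{nrem}[Earlier work]
The closest result is due to Rodriguez Hertz and Wang \cite{RW}, who recently classified the \emph{real-analytic} actions for all $n\ge3$. Their main tool is a convergence theorem for formal changes of coordinates, which does not apply to smooth actions. Katok and Rodriguez Hertz \cite{KRH} had treated analytic actions on $T^n$ with a large invariant measure. For smooth actions, Brown and Lee \cite{BL} showed that positive entropy forces $\Gamma$ to be commensurable to $\SL_n(\Z)$ and, for $n\ge4$, yields a measurable conjugacy to an affine action. Brown, Rodriguez Hertz and Wang \cite{BRW2} found a mechanism that produces invariant projective hypersurfaces in volume-preserving actions.
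\end{nrem}

\begin{nrem}[Scope]
Passing to a subgroup is necessary in Theorem \ref{thm:A}, as the product of the projective action with a finite action on the circle shows. The bound $n\ge7$ is dictated by Proposition \ref{prop:pure}. We do not treat $3\le n\le6$, nor actions of finite differentiability.
\end{nrem}

\subsection*{Superrigidity at every point}
Zimmer's cocycle superrigidity describes the derivative of an action almost everywhere with respect to an invariant measure. The main step towards Theorem \ref{thm:A} is a version that needs no measure and holds everywhere.

\begin{bigthm}\label{thm:C}
In the situation of Theorem \ref{thm:A}, assume that the action has infinite image. After passing to a subgroup of finite index and possibly applying inverse-transpose to it, there is a continuous section $\theta$ of the projectivisation of $\Hom(\R^n,TM)$ which has rank at least $n-1$ everywhere and satisfies
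\[\theta(\gamma y)=D_y\gamma\circ\theta(y)\circ\gamma^{-1}\qquad\text{for all }\gamma\text{ and all }y\in M.\]
\end{bigthm}

Here is the idea. For an arbitrary point of $M$, we regard the singular values of the derivative as a function on a random Weyl chamber and rescale it. The derivative of the limit is an average of Lyapunov spectra of invariant measures, listed in various orders. In rank one such an average can cancel. In higher rank the $2\times2$ minors are averaged as well, because they are weakly continuous, and the resulting quadratic relations exclude cancellation. This use of minors is borrowed from the theory of microstructures in elasticity \cite{BJ}. It yields stable lines at every point, and $\theta$ then comes from the fundamental theorem of projective geometry, in the spirit of Mostow's proof of strong rigidity \cite{Mos}. Sections \ref{sec:measures}--\ref{sec:theta} carry this out. In Section \ref{sec:charts} we integrate $\theta$ to smooth charts, and in Section \ref{sec:global} we assemble them.

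\section{Invariant measures on the suspension}\label{sec:measures}
From now on $n\ge7$, and $\Gamma$ acts smoothly and with infinite image on the closed connected $n$-manifold $M$. This section fixes notation and extracts what we need from the literature.

\subsection{Conventions}
Let $\fa=\{t\in\R^n\mid\sum t_i=0\}$, with the maximum norm, and let $\fa^+=\{t_1\ge\dots\ge t_n\}$. We write $A$ for the group of diagonal matrices $e^t$, $U$ for the upper unipotent group, and $P=AU$. We set
\begin{gather*}
V=\langle e_2,\dots,e_n\rangle,\qquad L=\SL(V),\qquad \fa'=\{t\in\fa\mid t_1=0\},\\
\omega=\big(1,-\tfrac1{n-1},\dots,-\tfrac1{n-1}\big),\qquad \kappa=\tfrac n{n-1},\qquad c_0=\tfrac1{10n}.
\end{gather*}
The stabiliser $Q$ of the ray through $e_1$ is the product of $Q_0=e^{\R\omega}L$ and its unipotent radical $U_1$. By \emph{duality} we mean inverse-transpose followed by reversal of the basis. It preserves $P$ and replaces $t_i$ by $-t_{n+1-i}$.

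The word length in $\Gamma$ satisfies $|\gamma|=O(\log\|\gamma\|)$, where $\|\cdot\|$ is the Hilbert--Schmidt norm \cite{LMR}. The distance to the base point of $G/\Gamma$ has an exponential tail for the Haar measure \cite{KM2}. Hence, if we write $e^{k\omega}g=g_k\gamma_k$ with $\gamma_0=1$, and with $\gamma_k\in\Gamma$ minimising $\|g_k\|$ for $k\ge 1$, then for almost every $g$
\begin{equation}\label{eq:words}
\|g_k\|=e^{o(k)},\qquad |\gamma_l\gamma_k^{-1}|\le C(l-k)+o(l)\ \ (l\ge k),\qquad \sum_{i<k}|\gamma_{i+1}\gamma_i^{-1}|=O(k).
\end{equation}
The same holds with $-\omega$ in place of $\omega$.

The \emph{suspension} is $X=(G\times M)/\Gamma$, where $[g,y]=[g\gamma^{-1},\gamma y]$, with $G$ acting on the left. Fix a Riemannian metric $h$ on $M$ and a large number $R$, and put
\[h_g=\sum_{\gamma\in\Gamma}\|g\gamma^{-1}\|^{-R}\,\gamma^*h .\]
This defines a continuous metric on the fibres of $X\to G/\Gamma$. Its logarithmic derivatives along the $G$-action are bounded and continuous, because this is so for each weight.

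A \emph{measure} on $X$, or on a bundle over $X$, is always a probability measure that projects to the Haar measure on $G/\Gamma$. As $P$ is amenable, the suspension of any nonempty closed invariant subset of $M$ carries a $P$-invariant measure. By the Mautner phenomenon, the $A$-ergodic components of a measure invariant under $P$, or under $A(U\cap L)$, are invariant under the same group. The \emph{exponents} of an $A$-ergodic measure are the $n$ Lyapunov functionals $\fa\to\R$ of the fibrewise derivative. We use the following facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=1.1cm]
\item\label{F:rec} A finite measure on a vector space, projective space or flag variety which is invariant under a unipotent or positive diagonalisable matrix is carried by its fixed points. This follows from Poincar\'e recurrence.
\item\label{F:sr} A log-integrable cocycle over an ergodic probability-preserving action of $\SL_m(\R)$, $m\ge3$, with values in a real algebraic group is cohomologous to the product of a homomorphism and a cocycle into a compact group centralising its image \cite[Theorem 1.4]{FMa}.
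\item\label{F:nr} An $A$-ergodic measure on $X$ is invariant under the root group of every root that is not a positive multiple of an exponent \cite[Proposition 5.1]{BRW1}.
\item\label{F:bfh} Some $A$-ergodic measure on $X$ has a nonzero exponent. Otherwise the action would have subexponential growth of derivatives \cite[Theorem D]{BFH2} and so preserve a metric, and isometric actions in dimension less than $2n-2$ are finite; see \cite[Section 1]{BFH2}.
\end{enumerate}
We also use Moore's ergodicity theorem, the minimality of $\Gamma$ on $S^{n-1}$, the finiteness of the abelianisation of $\Gamma$, and $\mathrm H^1(\Gamma;\R^n)=0$; see \cite{Mar,Mos}.

\subsection{The possible exponents}

\begin{lem}\label{lem:types}
An ergodic $P$-invariant measure $\mu$ on $X$ either has only zero exponents or is, up to duality, of one of the following \emph{standard} types:
\begin{enumerate}[leftmargin=1.2cm]
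\item[$(T)$] $\mu$ is $G$-invariant, with exponents $t_1,\dots,t_n$;
\item[$(Q_c)$] $\mu$ is invariant under $Q$ but not $G$, with exponents $ct_1,t_2-t_1,\dots,t_n-t_1$ for some $c\in\R$.
\end{enumerate}
For standard $\mu$ there is a measurable framing in which $L$ acts by the representation $\R\oplus V$, up to a sign on each summand. After possibly applying duality to $\Gamma$, a standard measure exists.
\end{lem}

\begin{proof}
Let $\mu$ be $A$-ergodic, and write $i\to j$ if it is invariant under the root group of $t_i-t_j$. This relation is transitive, and by \ref{F:nr} it fails for at most $n$ ordered pairs. If two indices were incomparable, it would fail for at least $2n-2$ pairs. So a translate of $\mu$ by the Weyl group is $P$-invariant. By \ref{F:bfh}, the last claim thus follows from the first.

If $\mu$ is $P$-invariant, its stabiliser has codimension at most $n$ and therefore contains $Q$ or its dual. If the stabiliser is $G$, we apply \ref{F:sr}. Otherwise we may assume that it contains $Q$, and \ref{F:nr} gives exponents $c_j(t_j-t_1)$ with $c_j>0$ for $j\ge2$. By \ref{F:sr}, applied to the $L$-ergodic components, the restrictions of the exponents to $\fa'$ are the weights of an $n$-dimensional representation of $L$. This can only be $\R\oplus V$. So $c_j=1$, and the remaining exponent vanishes on $\fa'$.
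\end{proof}

We assume from now on that a standard measure exists. For a complete flag $W$ in $T_yM$, define $\sigma(g,W)\in\R^n$ by letting $\sigma_1+\dots+\sigma_j$ be the logarithm of the ratio of the volume elements of $h_g$ and $h$ on $W_j$. The derivative of $t\mapsto\sigma(e^tg,W)$ at $0$ is a bounded continuous function $\psi\colon\hat X\to\Hom(\fa,\R^n)$ on the bundle $\hat X\to X$ of fibrewise flags.

A \emph{standard list} is a linear map $\fa\to\R^n$ which is either $t\mapsto t$, in which case we set $m=1$, or is obtained from $(t_2-t_1,\dots,t_n-t_1)$ by inserting an entry $ct_1$ in some place $m\in\{1,\dots,n\}$. A \emph{list} is a standard list, the composition of one with duality, or zero.

\begin{lem}\label{lem:lists}
Let $\nu$ be an $A$-ergodic measure on $\hat X$ over an ergodic $P$-invariant measure $\mu$. If $\nu$ is $P$-invariant, then $\int\psi\,d\nu$ is a list whose entries are the exponents of $\mu$. If $\mu$ is standard and $\nu$ is invariant under $U\cap L$, then $\int\psi\,d\nu$ agrees on $\fa'$ with a standard list.
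\end{lem}

\begin{proof}
We may assume that $\mu$ is standard. In the framing of Lemma \ref{lem:types}, the distribution of the flag, averaged over the signs, is invariant under $P\cap L$. By \ref{F:rec} the flag is almost surely the flag of $(e_2,\dots,e_n)$ with the trivial summand inserted somewhere. The weights of $\fa'$ are distinct, so the coordinate lines are the Oseledets lines. If $\mu$ has type $(T)$ and $\nu$ is $P$-invariant, the same argument for $G$ in place of $L$ gives the list $t$.
\end{proof}

\subsection{Realising formal charts}
We will twice use the following version of Sternberg's argument \cite{Ste}; compare \cite{KS}. Formal maps to $M$ are written in exponential coordinates.

\begin{lem}\label{lem:stern}
Let $\gamma_k$ satisfy \eqref{eq:words}, let $y\in M$, and let $B_k\in\mathrm{GL}_d(\R)$ satisfy $\|B_lB_k^{-1}\|\le e^{-\delta(l-k)+o(l)}$ for $l\ge k$ and some $\delta>0$. Let $\phi_k\colon(\R^d,0)\to(M,\gamma_ky)$ be formal maps whose coefficients in each degree are at most $e^{o(k)}$, such that $\gamma_k\phi_0B_0=\phi_kB_k$. Then there is a smooth map $\Phi\colon\R^d\to M$ such that $\Phi_k=\gamma_k\Phi B_k^{-1}$ has Taylor series $\phi_k$ and, for each $j$, has $C^j$-norm at most $e^{o(k)}$ on a ball of radius $e^{-o(k)}$. The $C^j$-norms of $\Phi$ on compact sets are bounded in terms of the implied bounds.
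\end{lem}

\begin{proof}
Truncate $\phi_l$ in degree $m$ and put $\Phi_{k,l}=\gamma_k\gamma_l^{-1}\phi_l^{\le m}B_lB_k^{-1}$. On a suitable ball of radius $e^{-o(k)}$, the distance between $\Phi_{k,l}$ and $\Phi_{k,l+1}$ is at most $e^{(C-m\delta)(l-k)+o(l)}$. Their $C^{2j}$-norms are at most $e^{C_j(l-k)+o(l)}$, and neither $C$ nor $C_j$ depends on $m$. For large $m$, interpolation shows that $\Phi_{k,l}$ converges in $C^j$ as $l\to\infty$, with the asserted bound. The same distance estimate shows that the limit $\Phi_k$ does not depend on $m$. The maps $\gamma_k^{-1}\Phi_kB_k$ agree with each other and their domains exhaust $\R^d$.
\end{proof}

\section{Singular values at large scale}\label{sec:profiles}
We now pass from invariant measures to arbitrary points of $M$.

\subsection{Profiles}
Fix a probability measure $\Prob$ on $G$ with a smooth, compactly supported, bi-$\SO(n)$-invariant density. For $g\in G$ let $F_i(g)=g^{-1}\langle e_{n-i+1},\dots,e_n\rangle$. Let $t\in\fa^+$ and let $g,g'$ lie in a compact set. Then
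\begin{equation}\label{eq:face}
h_{e^tg}\asymp h_{e^tg'}\qquad\text{if }F_{n-j}(g)=F_{n-j}(g')\text{ for all }j\text{ with }t_j>t_{j+1},
\end{equation}
because $e^tg'g^{-1}e^{-t}$ is bounded. For $s>0$ put $h^s_g=h_{e^{s\omega}g'}$, where $g'\in\SO(n)$ is a measurable function of $F_{n-1}(g)$ with $F_{n-1}(g')=F_{n-1}(g)$.

Let $S(y,g;t)\in\R^n$ consist of the logarithms of the singular values of the identity $(T_yM,h)\to(T_yM,h_{e^tg})$, in decreasing order. It is uniformly Lipschitz in $t$. Given $y_i\in M$, $g_i\in\mathrm{supp}\,\Prob$ and powers of two $k_i\to\infty$, the maps $t\mapsto S(y_i,g_i;k_it)/k_i$ subconverge to a Lipschitz map $S\colon\fa^+\to\R^n$ with $S(0)=0$. We call $S$ a \emph{profile} if all $g_i$ lie in the sets $\Omega_\eps(y_i)$ of the next lemma, for one $\eps$. If $h$ is replaced by $h^{sk_i}_{g_i}$ for a rational $s>0$, we speak of an \emph{$s$-profile}. An $s$-profile vanishes at $s\omega$.

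\begin{lem}\label{lem:young}
For $\eps>0$ and $y\in M$ there are sets $\Omega_\eps(y)$ of $\Prob$-measure at least $1-\eps$ with the following property. For every profile $S$ and almost every $t\in\fa^+$ there is a random list $\ell$ with
\begin{equation}\label{eq:minors}
DS(t)=\mathbf E(\ell)\qquad\text{and}\qquad\Lambda^2DS(t)=\mathbf E(\Lambda^2\ell).
\end{equation}
The values of $\ell$ are limits of lists of exponents of ergodic $P$-invariant measures. If all these measures are standard, then $s$-profiles satisfy \eqref{eq:minors} after restriction to $\fa'$, with $\ell$ standard.
\end{lem}

\begin{proof}
We begin with a variance estimate in the manner of \cite{CE}. Let $W$ be a coordinate flag of an $h$-orthonormal basis of $T_yM$, or of an $h_g^{sk}$-orthonormal basis that depends measurably on $F_{n-1}(g)$. Let $u(\cdot)$ be the root group of a positive root $\alpha$, taken in $L$ in the second case. Then $W$ does not change when $g$ is replaced by $u(r)g$. For $f\in C_c^\infty(\hat X)$ and $r\in\R$ put
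\[\Delta_t(g)=f[u(r)e^tg,W]-f[e^tg,W].\]
We have $u(r)e^{t'}=e^{t'}u(re^{-\alpha(t')})$, and $\Delta_t$ has derivative $O(e^{\alpha(t)})$ along $u(\cdot)$. A change of variables therefore gives $\int\Delta_t\Delta_{t'}\,d\Prob=O(e^{\alpha(t)-\alpha(t')})$ for $0\le\alpha(t)\le\alpha(t')$. So for a ball $B\subset\fa^+$, the mean of $\Delta_t$ over $t\in kB$ has second moment $O(1/k)$, uniformly in $y$. This is summable over powers of two.

By Chebyshev's inequality we can choose $\Omega_\eps(y)$ so that each of these means, for rational $B,r,s$ and a countable dense set of $f$, tends to zero uniformly in $y$ and $g\in\Omega_\eps(y)$. By the ergodic theorem and Egorov's theorem we may also assume that $e^{kB}g\Gamma$ equidistributes uniformly in $G/\Gamma$. Then every limit $\nu$ of the distributions of $[e^tg_i,W]$, $t\in k_iB$, is a measure in our sense. In the first case it is $P$-invariant. In the second it is invariant under $A(U\cap L)$ and lies over a $P$-invariant measure.

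Pass to a subsequence along which these distributions converge, and along which $\sigma(e^{k_it}g_i,W)/k_i$ converges to a map $\sigma^W(t)$ for each of the $n!$ coordinate flags. In the second case $\sigma$ is taken relative to $h^{sk_i}_{g_i}$. Derivatives and their minors are weakly continuous under uniform convergence of uniformly Lipschitz maps \cite{Ball}. So the mean of $(D\sigma^W,\Lambda^2D\sigma^W)$ over $B$ equals $\int(\psi,\Lambda^2\psi)\,d\nu$.

Let $\nu'$ be an $A$-ergodic component of $\nu$ and $\ell=\int\psi\,d\nu'$. At a $\nu'$-typical point the rescalings of $\sigma$ converge to $\ell$, by the ergodic theorem. The same weak continuity thus gives $\int\Lambda^2\psi\,d\nu'=\Lambda^2\ell$. By Lemma \ref{lem:lists} and Lebesgue differentiation, each $\sigma^W$ satisfies \eqref{eq:minors}.

Finally, Gram--Schmidt orthogonalisation with pivoting computes singular values up to bounded factors. So at each point $S$ agrees with one of the $\sigma^W$. Two Lipschitz maps have the same derivative almost everywhere on the set where they agree, and the claim follows.
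\end{proof}

For profiles and lists alike, we write $Z_j$ for the sum of the first $j$ entries.

\subsection{The types do not mix}

\begin{prop}\label{prop:pure}
Every ergodic $P$-invariant measure on $X$ is standard.
\end{prop}

\begin{proof}
On the subspace $t_1=t_n=0$, a standard list satisfies
\begin{align*}
Z_1&=[m>1]\,t_2,& Z_{n-2}&=-[m\le n-2]\,t_{n-1},\\
Z_2&=t_2+[m>2]\,t_3,& Z_{n-3}&=-t_{n-1}-[m\le n-3]\,t_{n-2},
\end{align*}
where a bracket is $1$ if its condition holds and $0$ otherwise. For dual lists one replaces $t_i$ by $-t_{n+1-i}$. Fix a profile and a point where \eqref{eq:minors} holds. Let $p$ be the probability that $\ell$ is standard, $q_j$ the probability that it is standard with $m>j$, and $r_j=p-q_j$.

\smallskip
\noindent\emph{Step 1: $p\in\{0,1\}$.} Consider $(Z_1,Z_2)$ on the plane spanned by $e_2-e_4$ and $e_3-e_4$. It vanishes for dual lists, as $n\ge7$, and has determinant $[m>2]$ for standard ones. Likewise consider $(Z_{n-2},Z_{n-3})$ on the plane spanned by $e_{n-1}-e_4$ and $e_{n-2}-e_4$. Then \eqref{eq:minors} gives
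\begin{equation}\label{eq:quadratic}
q_2=q_1q_2\qquad\text{and}\qquad r_{n-3}=r_{n-2}r_{n-3}.
\end{equation}
If $p<1$, then $q_1,r_{n-2}<1$. Hence $p\le q_2+r_{n-3}=0$.

\smallskip
\noindent\emph{Step 2: $p$ is almost everywhere constant on $\fa^+$.} Let $b=e_3-2e_4+e_{n-2}$. The functions $Z_1$ and $Z_{n-2}$ are constant in direction $b$, and hence so is
\[\partial_{e_2-e_4}Z_1-\partial_{e_{n-1}-e_4}Z_{n-2}=q_1+r_{n-2}\in[p,2p].\]
So $p$ is constant on almost every segment in direction $b$. The derivative $\partial_b(Z_2-Z_{n-3})$ is at least $1$ where $p=1$ and at most $0$ where $p=0$. The difference quotient of $Z_2-Z_{n-3}$ is thus a continuous function, on the connected space of such segments, that avoids $(0,1)$. This proves the claim.

\smallskip
\noindent\emph{Step 3: $p$ does not depend on the point of $M$ or the chamber.} The slope of $Z_1+Z_2$ in direction $e_2-e_3$ is at least $1$ if $p=1$, and is $0$ if $p=0$. So $p$ can be read off from any one segment in this direction, which we choose in the face $t_4=\dots=t_n$. By compactness, for $g\in\Omega_\eps(y)$ and all powers of two $k\ge k(\eps)$, the corresponding difference quotient of $S(y,g;k\,\cdot)/k$ is either less than $1/4$ or greater than $3/4$, with the same alternative for $k$ and $2k$. This defines $p(y,g)\in\{0,1\}$ for every $y$ and almost every $g$.

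By \eqref{eq:face}, $p(y,g)$ depends only on $y$ and $(F_{n-3},F_{n-2},F_{n-1})(g)$. Using instead $Z_{n-3}+Z_{n-2}$, the direction $e_{n-2}-e_{n-1}$ and the face $t_1=\dots=t_{n-3}$, it depends only on $y$ and $(F_1,F_2,F_3)(g)$. Since $3<n-3$, the stabilisers of these two partial flags generate $\SO(n)$. So $p(y,\cdot)$ is almost everywhere a constant $p(y)$. This constant is detected, with probability at least $3/4$, at the single scale $k(1/4)$. It is therefore locally constant in $y$, and so constant.

\smallskip
Now let $\mu$ be ergodic and $P$-invariant. For $\mu$-almost every $[g,y]$ and almost every $u\in U$, the vector $S(y,ug;kt)/k$ converges to the exponents of $\mu$ at $t$, in decreasing order. By \eqref{eq:face} the same holds on $\fa^+$ with $ug$ replaced by almost any element of $G$. So $p=1$ if and only if $\mu$ is standard. As one standard measure exists, all are standard.
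\end{proof}

\subsection{There is no cancellation}
In Section \ref{sec:sinks} we will reduce to the following situation.
\begin{equation}\tag{H}\label{H}
\text{Every ergodic $P$-invariant measure has type $(T)$, or $(Q_c)$ with $c\ge-c_0$.}
\end{equation}
We use repeatedly that if consecutive singular values have ratio $\lambda$, then a bounded change of the target metric moves the corresponding singular subspaces by $O(1/\lambda)$.

\begin{prop}\label{prop:gaps}
Assume \eqref{H}. Then every profile $S$ has the following properties.
\begin{enumerate}
\item\label{gap1} $S_j(t)-S_{j+1}(t)\ge t_j-t_{j+1}-8c_0|t|$ for $2\le j<n$ and $t\in\fa^+$.
\item\label{gap2} On the ray $s\mapsto s\omega$ we have $S_2=\dots=S_n$, the slope of $S_2$ is at most $-1/(n-1)$, and the slope of $S_1-S_2$ is at least $\kappa-c_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $t=s\omega+b$ with $b\in\fa'$. Then $t_j-t_1=b_j-\kappa s$ for $j\ge2$, and $\fa^+$ is given by $\kappa s\ge b_2\ge\dots\ge b_n$. By Lemma \ref{lem:young}, profiles and $s_0$-profiles alike have the form
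\[Z_j=b_2+\dots+b_j+u_j(s,b_{j+1})\qquad(j<n),\]
where the derivative of $u_j$ in its second variable is $q_j\in[0,1]$. Both satisfy $(1-q_1)q_2=0$, because the plane used for this in \eqref{eq:quadratic} lies in $\fa'$. Integrate this relation over $0<b_3<x<b_2<x'$. For almost every $s$, and so by continuity for every $s$, we obtain
\begin{equation}\label{eq:product}
\big(x'-x-u_1(s,x')+u_1(s,x)\big)\cdot\big(u_2(s,x)-u_2(s,0)\big)=0\qquad(0<x<x'\le\kappa s).
\end{equation}

\noindent\emph{Step 1: restarting at $s\omega$.} Fix a rational $s>0$ and consider an $s$-profile, formed from the same sequence as $S$, on the slice $s\omega+\fa'$. In this step $Z_j$ and $u_j$ refer to it, so $u_j(s,0)=0$. At a point with $b_2=b_3=b_4=x>0$, its first two entries add up to $x+u_2(s,x)$, and its third is at least $x-u_2(s,x)$. As the entries decrease, $u_2(s,x)\ge x/3$. So \eqref{eq:product} gives $u_1(s,x)=x$. On the segment
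\[b(x)=x\big(0,1,-\tfrac1{n-2},\dots,-\tfrac1{n-2}\big),\qquad0\le x\le\kappa s,\]
the first entry of the $s$-profile is therefore $x$, and the second is $u_2(s,-\tfrac x{n-2})\le0$.

\smallskip
\noindent\emph{Step 2: the shape of $S_1$.} Go back to finite $k=k_i$ and measure lengths and angles in $h^{sk}_{g_i}$. By Step 1, the most expanded lines for the parameters $x$ and $\kappa s$ make an angle of at most $e^{-kx+o(k)}$. Consider a unit vector whose component along the latter line is $e^{-k(z+o(1))}$, where $z\in[0,\infty]$. Its length at parameter $x$ is $e^{k(x-z)+o(k)}$ if $x>z$, and at most $e^{o(k)}$ otherwise. Apply this to the rescaled vectors of an $h$-orthonormal basis. As $S_1$ is the largest of their growth rates and is nondecreasing in $b_2$, we find
\begin{equation}\label{eq:shape}
S_1(s\omega+b)=\varphi(s)+\max\big(0,b_2-z(s)\big)\qquad\text{with }0\le z(s)\le\kappa s .
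\end{equation}
By continuity this holds for all $s$, and $\varphi$ and $z$ are Lipschitz.

\smallskip
\noindent\emph{Step 3: $z(s)\ge(\kappa-c_0)s$.} We now return to the notation $q_j$, $Z_j$ for $S$ itself. By \eqref{eq:shape}, $q_1=0$ where $b_2<z(s)$, and there $\partial_sS_1\ge-c_0$ by \eqref{H}. Where $b_2>z(s)$ we have $q_1=1$ and $\partial_sS_1=-\kappa$. Comparing the two, $z'\ge\kappa-c_0$ almost everywhere on $\{0<z<\kappa s\}$. Also $z'=\kappa$ almost everywhere on $\{z=\kappa s\}$. So the zero set of $z$ is an interval $[0,s_0]$, and it remains to show $s_0=0$. At $s_0\omega$ we have $S_1=-\kappa s_0$, while $Z_n\ge-(n+c_0)s_0$ by \eqref{H}. Since $nS_1\ge Z_n$ and $n\kappa=n+\kappa$, this forces $s_0=0$.

\smallskip
So on the cone $b_2<(\kappa-c_0)s$ only lists with $m=1$ occur. This gives \ref{gap2}, and it gives $S_j-S_{j+1}=t_j-t_{j+1}$ on that cone for $j\ge2$. For \ref{gap1}, compare $t$ with $s\omega+(1-c_0)b$, using that each $S_j$ is $1$-Lipschitz in $b$ and that $|b|\le2|t|$.
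\end{proof}

\section{Attracting hypersurfaces}\label{sec:sinks}
This section removes the measures that violate \eqref{H}. For $c<0$ let
\[Y_c=\big((\R^n\setminus0)\times\R\big)\big/\,(v,\tau)\sim(sv,s^{-c}\tau),\quad s>0.\]
This is a line bundle over $S^{n-1}$. The group $G$ acts on it through the first factor and commutes with the involutions $j_\pm(v,\tau)=(-v,\pm\tau)$. We identify $V\times\R$ with the part over a hemisphere by $(w,\tau)\mapsto(e_1+w,\tau)$. There $Q_0$ acts by a linear representation $\pi$, and the unipotent element $n_w$ that fixes $V$ and sends $e_1$ to $e_1+w$ acts by translation. The next proposition is close in method to \cite{BRW2}.

\begin{prop}\label{prop:sink}
Let $\mu$ have type $(Q_c)$ with $c<0$. Then there are finitely many disjoint open subsets of $M$, permuted by $\Gamma$, each of which is diffeomorphic to $Y_c$ or $Y_c/j_\pm$ equivariantly for a subgroup of finite index. The measure $\mu$ is carried by the suspension of their zero sections.
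\end{prop}

\begin{proof}
All exponents of $a=e^\omega$ are negative. The $a$-ergodic components of $\mu$ have disjoint basins, which contain an open set in almost every fibre, so there are countably many. They are permuted by $A$, so there is only one. By \cite{RuW}, almost every fibre measure is then equidistributed on finitely many atoms. By Moore's theorem, every nontrivial element of $A$ has finitely many ergodic components, and hence again only one. Below, \emph{signs} are the maps $(w,\tau)\mapsto(\pm w,\pm\tau)$.

\smallskip
\noindent\emph{Step 1: charts equivariant under $Q_0$.} Apply \ref{F:sr} to the group of $m$-jets, in which reductive subgroups are linearisable. This gives $m$-jets of charts $(V\times\R,0)\to M$ at the atoms in which $L$ acts by $\pi$, up to signs. By \ref{F:rec}, the element $a$ then acts by jets commuting with $\pi(L)$. These have the form $(\phi(\tau)w,\chi(\tau))$. The functions $|\phi(0)|$ and $|\chi'(0)|$ are $L$-invariant and so constant, which identifies the linear part with $\pi(a)$ up to signs. The weights of the nonlinear terms under $\pi(a)$ are nonzero multiples of $c$. They can therefore be removed degree by degree, compatibly with $L$, by summing geometric series. Here and below we use that a transfer function between log-integrable cocycles grows subexponentially along almost every orbit.

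The only jets that commute with $\pi(L)$ and $\pi(a)$ are the scalings of the two factors. By \ref{F:rec} and ergodicity, all of $Q_0$ now acts by $\pi$ up to signs, and the jets are unique up to signs and constant scalings. So they can be chosen compatibly for all $m$, and Lemma \ref{lem:stern} realises them by smooth maps $\Phi\colon V\times\R\to M$. These are open embeddings, and different atoms give disjoint images. A measurable $a$-equivariant family of germs is determined by its Taylor series, by recurrence and since $\pi(a)$ contracts. Hence the finite set $\cS(g)$ of all these maps over $g$, with all signs, satisfies
\[\cS(g\gamma^{-1})=\gamma\,\cS(g)\qquad\text{and}\qquad\cS(qg)=\cS(g)\,\pi(q)^{-1}\quad(q\in Q_0).\]

\noindent\emph{Step 2: the group $U_1$.} Let $u$ lie in the root group of $t_1-t_j$. It preserves $\mu$, so we can compare $\Phi\in\cS(g)$ and $\Phi'\in\cS(ug)$ at the same atom. Let $t\in\fa$ satisfy $t_1=t_j>0$. Replacing $g$ by $e^{kt}g$ conjugates $\Phi'^{-1}\Phi$ by $\pi(e^{kt})$, which contracts the axis $0\times\R$. By recurrence, these conjugates are $C^2$-bounded on a fixed ball for infinitely many $k$. So $\Phi'^{-1}\Phi$ is defined on the whole axis, its last component is linear there, and its $e_i$-component vanishes there whenever $t_i\ge t_1$. We can arrange the last condition for any given $i$. So $\Phi'^{-1}\Phi(0,\tau)=(0,\pm\lambda\tau)$ with $\lambda>0$.

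By ergodicity $\lambda$ depends only on $u$. It is a character that is invariant under conjugation by $A$, so $\lambda=1$. Therefore
\[\Psi\colon g^{-1}(e_1,\tau)\longmapsto\{\Phi(0,\tau)\mid\Phi\in\cS(g)\}\]
assigns to almost every fibre of $Y_c$ a well-defined finite set of curves in $M$, equivariantly for $\Gamma$.

\smallskip
\noindent\emph{Step 3: the elements $n_w$.} Fix $w\ne0$ and put $g'=n_w^{-1}g$. The points $a^kg$ and $a^kg'$ are asymptotic. For almost every $g$, they lie simultaneously in a Lusin set for $\cS$ infinitely often. So there is a bijection $\Phi\mapsto\Phi'$ from $\cS(g)$ to $\cS(g')$ such that $\pi(a^k)\Phi^{-1}\Phi'\pi(a^{-k})$ tends to the identity in $C^\infty$ along a subsequence. It follows that $\Phi^{-1}\Phi'$ is defined everywhere and that its derivatives of high order vanish, so it is a polynomial of bounded degree.

The stabiliser of $w$ in $Q_0$ commutes with $n_w$, so by \ref{F:rec} its image under $\pi$ commutes with this polynomial. This stabiliser has open orbits in $V\times\R$, and its subgroup fixing a generic point $(w',\tau)$ fixes only $\langle w,w'\rangle\times\R$. So the polynomial is $(w',\tau)\mapsto(\lambda w'+\beta w,\lambda'\tau)$, and the limit above shows $\lambda=\lambda'=1$.

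By ergodicity and $Q_0$-equivariance, $|\beta|$ is a constant independent of $w$. It is nonzero, since otherwise $n_w$ would preserve the atoms and $\mu$ would be $G$-invariant. We rescale $V$ so that $|\beta|=1$. Composing the transitions for linearly independent $w$ and $w'$ shows that the sign of $\beta$ depends only on $\Phi$. We keep those $\Phi$ for which $\beta=1$.

\smallskip
\noindent\emph{Step 4: assembly.} By Step 3, for almost every $g$, the assignment $\Psi$ agrees almost everywhere over the hemisphere $g^{-1}(e_1+V)$ with the family of embeddings $\Phi\circ g$. These restrict to distinct curves on every fibre, and by continuity the families agree on overlaps. As $S^{n-1}$ is simply connected, they assemble to finitely many local diffeomorphisms $Y_c\to M$, permuted by $\Gamma$. We pass to a subgroup for which each is equivariant.

Given two points of $Y_c$, the powers of a suitable proximal element of $\Gamma$ move both to the zero section, which is a minimal set. So two of our maps have equal or disjoint images. Each map is injective over almost every hemisphere, so it can only identify points over antipodal points of the sphere. If it does, the set of points with such a partner is open and invariant and meets the zero section, so it is everything. The partner map is then a smooth equivariant involution. On the fibre over an attracting fixed point it commutes with a linear contraction, so it is linear. These fibres are dense, and the slope is a continuous invariant function. So the involution is $j_+$ or $j_-$.
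\end{proof}

We call these open sets \emph{basins}. By the argument in Step 4, two basins are equal or disjoint, even if they come from different measures. By recurrence, an ergodic $P$-invariant measure that charges the suspension of a basin lives on its zero section and has the same $c$.

Only finitely many basins have $c<-c_0$. Otherwise we could take a limit of measures carried by disjoint orbits of such basins. The sum of the exponents at $\omega$ is the integral of a bounded continuous function. It equals $c-n$ in type $(Q_c)$ and $0$ in type $(T)$. So the limit would have a positive proportion of components with $c<0$, and would charge one of the countably many basins. As basins are open, this contradicts disjointness.

The map $\tau\mapsto\mathrm{sign}(\tau)|\tau|^\eps$ is a $G$-equivariant homeomorphism $Y_c\to Y_{\eps c}$. It commutes with $j_\pm$ and is a diffeomorphism off the zero section. Using it on the basins with $c<-c_0$ gives:

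\begin{cor}\label{cor:H}
After passing to a subgroup of finite index and changing the smooth structure of $M$ along the zero sections of finitely many basins, the action is smooth and satisfies \eqref{H}.
\end{cor}

\section{Stable lines and the proof of Theorem \ref{thm:C}}\label{sec:theta}
We first assume \eqref{H}. For $i=1,2$ let $\omega_i\in\fa^+$ be the element with $t_{n-i}-t_{n-i+1}=1$ on which the other simple roots vanish. By Proposition \ref{prop:gaps} and compactness, on the cone spanned by $\omega_i$ and $\omega_1+\omega_2$ we have
\[(S_{n-i}-S_{n-i+1})(y,g;t)\ge|t|/4\qquad\text{for }g\in\Omega_\eps(y)\text{ and }|t|\ge t(\eps).\]
So the $i$-dimensional subspace of $T_yM$ that is most contracted for $h_{e^tg}$ converges as $t\to\infty$ in this cone, uniformly in $y$ and $g\in\Omega_\eps(y)$. Taking $t\in\R\omega_i$ and using \eqref{eq:face}, we see that the limit depends only on $F_i(g)$. We denote it by $E_i(y,F_i)$. It is defined for every $y$ and almost every $F_i$, and has three properties:
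\begin{itemize}[leftmargin=0.8cm]
\item $E_1(y,F_1)\subset E_2(y,F_2)$ for almost every flag $F_1\subset F_2$;
\item $E_1(\gamma y,\gamma F_1)=D\gamma\,E_1(y,F_1)$;
\item $y\mapsto E_1(y,\cdot)$ is continuous for convergence in measure.
\end{itemize}

\begin{lem}\label{lem:nondeg}
If $W\subset T_yM$ has dimension $n-2$, then $E_1(y,F_1)\not\subset W$ for almost every $F_1$.
\end{lem}

\begin{proof}
By Lebesgue density and recurrence in $G/\Gamma$, a subset of $\RP^{n-1}$ of positive measure has $\Gamma$-translates whose measure tends to $1$. So if the lemma fails, then by continuity there is a point $y$ at which the essential span of $E_1(y,\cdot)$ has dimension at most $n-2$. These points form a closed invariant set, whose suspension carries an ergodic $P$-invariant measure $\mu$.

As $\mu$ is $U$-invariant, for $\mu$-almost every $[g,y]$ the most contracted Oseledets line of $e^{\omega_1}$ lies in this essential span. As $\mu$ is $L$-invariant, so does the corresponding line at $[lg,y]$ for almost every $l\in L$. In the framing of Lemma \ref{lem:types} these are the lines $\R l^{-1}e_n$. They span a space of dimension $n-1$, a contradiction.
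\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume \eqref{H}, fix $y$, and write $E(v)=E_1(y,\R v)$. For almost all $v,v'$ the lines $E(v)$, $E(v')$ and $E(v+v')$ are coplanar. By Lemma \ref{lem:nondeg} they are distinct, and the lines of three generic vectors are independent. Fix a generic $v_0$ and a nonzero $w_0\in E(v_0)$. For almost every $v$ there is a unique $\vartheta(v)\in E(v)$ with $w_0+\vartheta(v)\in E(v_0+v)$, and it is nonzero.

The line $E(v_0+v+v')$ lies in both $\langle w_0+\vartheta(v),\vartheta(v')\rangle$ and $\langle w_0+\vartheta(v'),\vartheta(v)\rangle$, so it is spanned by $w_0+\vartheta(v)+\vartheta(v')$. Since $\vartheta(v+v')\in\langle\vartheta(v),\vartheta(v')\rangle$, we get $\vartheta(v+v')=\vartheta(v)+\vartheta(v')$ almost everywhere. Being measurable, $\vartheta$ agrees almost everywhere with a linear map. This map has rank at least $n-1$ by Lemma \ref{lem:nondeg}.

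A linear map of rank at least two is determined up to a scalar, among all nonzero linear maps, by its effect on almost every line. So the class $\theta(y)$ of $\vartheta$ is well defined, and it inherits equivariance and continuity from $E_1$.

In general we apply this to the smooth structure of Corollary \ref{cor:H}. In a basin, pull $\theta$ back along $v\mapsto(v,\pm1)$ to an equivariant map $\theta'$ from $\R^n\setminus0$ to the projectivisation of $\mathrm{End}(\R^n)$. The map $g\Gamma\mapsto g\,\theta'(g^{-1}e_1)\,g^{-1}$ sends the Haar measure to an $LU_1$-invariant one. Only scalars commute with the perfect group $LU_1$, so $\theta'$ is the class of the identity by \ref{F:rec}. Thus
\begin{equation}\label{eq:basin}
\text{in a basin, $\theta(v,\tau)$ is the class of the derivative of $v\mapsto(v,\tau)$.}
\end{equation}
This is continuous and of rank at least $n-1$ in the original smooth structure too.
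\end{proof}

\section{Charts}\label{sec:charts}
We assume \eqref{H} until the proof of Theorem \ref{thm:A}. Let $\hat M\subset\Hom(\R^n,TM)$ be the set of representatives of $\theta$. The group $\Gamma$ acts on it by $\gamma\vartheta=D\gamma\circ\vartheta\circ\gamma^{-1}$. By compactness, all but the smallest singular value of $\vartheta\in\hat M$ are comparable to $\|\vartheta\|$. We embed $M$ in a Euclidean space in order to measure derivatives and differences.

Let $F\subset\R^n$ be a subspace of dimension at least two. An \emph{$F$-chart} is a $C^1$-map $f$ from a connected open subset of $F$ to $M$ such that $Df(v)=\hat f(v)|_F$ for some $\hat f(v)\in\hat M$ over $f(v)$. The lift $\hat f$ is unique and continuous. A \emph{chart} is an $\R^n$-chart; it need not be an immersion. If $f$ is a chart, then so are $\gamma f\gamma^{-1}$ and the precomposition of $f$ with any \emph{homothety} $v\mapsto sv+v_0$, $s\ne0$.

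\subsection{Charts on hyperplanes}
Fix $\vartheta\in\hat M$ of norm one over $y$. For $g\in G$ let $H=F_{n-1}(g)$, and write $e^{k\omega}g=g_k\gamma_k$ as in \eqref{eq:words}. Then $\gamma_k|_H=e^{-k/(n-1)}g_k^{-1}g|_H$. We say that an estimate holds \emph{uniformly} if, for each $\eps$, its implied bounds are independent of $\vartheta$ and of $g$ outside a set of $\Prob$-measure $\eps$, which may depend on $\vartheta$.

Let $\beta_k$ be the smallest singular value of $\gamma_k\vartheta/\|\gamma_k\vartheta\|$ on $\gamma_kH=g_k^{-1}V$. For $u$ in the unit ball of $U_1$, replacing $g$ by $e^{-k\omega}ue^{k\omega}g$ changes $\Prob$ by $O(e^{-k})$. It allows the same $\gamma_k$ to be used, at the cost of a power of $\|g_k\|$, and it moves the hyperplane to $g_k^{-1}u^{-1}V$. As $\gamma_k\vartheta$ has at most one small singular value, the proportion of $u$ for which $\beta_k<\eta$ is $O(\|g_k\|^C\eta)$. By the Borel--Cantelli lemma, $\beta_k=e^{-o(k)}$ uniformly. By Fatou's lemma, for almost every $g$ there is a subsequence along which $\|g_k\|$ and $1/\beta_k$ are bounded. We call it the \emph{bounded subsequence}.

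Thus $D\gamma_k\circ\vartheta|_H=\lambda_k\iota_k$, where $\lambda_k>0$ and all singular values of $\iota_k$ are $e^{o(k)}$, the largest being $1$. Let $\nu_k$ be the derivative of $\gamma_k$ at $y$ normal to the hyperplane $\vartheta(H)$. By Proposition \ref{prop:gaps}\,\ref{gap2} and the interlacing of singular values, $\log\nu_k$ and $\log\lambda_k$ are the first two entries of $S(y,g;k\omega)$ up to $o(k)$. So for $l\ge k$ we have, uniformly,
\begin{equation}\label{eq:rates}
\frac{\lambda_l}{\lambda_k}\le e^{-\frac{l-k}{n-1}+o(l)}\qquad\text{and}\qquad\frac{\nu_l}{\nu_k}\ge\frac{\lambda_l}{\lambda_k}\,e^{(\kappa-c_0)(l-k)-o(l)}.
\end{equation}
We call $H$ \emph{good at $y$} if it comes from a $g$ with all these properties. At every $y$, almost every hyperplane is good.

\begin{lem}\label{lem:leaves}
If $H$ is good at $y$, there is a smooth $H$-chart $\Phi\colon H\to M$ with $\hat\Phi(0)=\vartheta$. For each $j$, its $C^j$-norm on the unit ball is bounded uniformly. If $F\subset H$, then every $F$-chart $f$ with $\hat f(0)=\hat\Phi(w)$ is given by $f(v)=\Phi(w+v)$.
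\end{lem}

\begin{proof}
\emph{Construction.} We look for formal maps $\phi_k$ as in Lemma \ref{lem:stern}, with $B_k=\lambda_k$ and linear part $\iota_k$. Let $D_{k,l}$ be the derivative of $\gamma_l\gamma_k^{-1}$ at $\gamma_ky$. It is block triangular, so \eqref{eq:rates} gives $\|D_{k,l}^{-1}\|\le e^{o(l)}\lambda_k/\lambda_l$. In degree $j\ge2$ the equation reads
\[D_{k,k+1}\phi_k^{(j)}-(\lambda_{k+1}/\lambda_k)^j\phi_{k+1}^{(j)}=R_k,\]
where $R_k$ is determined by lower degrees and is at most $e^{o(k)}$ by induction. It is solved by $\phi_k^{(j)}=\sum_{l\ge k}(\lambda_l/\lambda_k)^jD_{k,l+1}^{-1}R_l$, which is again at most $e^{o(k)}$. Lemma \ref{lem:stern} now gives $\Phi$, with uniform bounds. Each $\Phi_k$ embeds a ball of radius $e^{-o(k)}$, so $\Phi$ is an immersion.

\smallskip
\noindent\emph{$\Phi$ is an $H$-chart.} Let $\vartheta'\in\hat M$ lie over $y'=\Phi(w)$. The points $\gamma_ky'$ and $\gamma_ky$ are exponentially close, and so are $\lambda_k^{-1}D(\gamma_k\Phi)(w)$ and $\iota_k$. So the derivative of $\gamma_k$ at $y'$ normal to the image of $\Phi$ is comparable to $\nu_k$. By continuity of $\theta$, the normalisation of $D\gamma_k\circ\vartheta'|_H$ is asymptotic to $\pm\iota_k$ along the bounded subsequence. In particular its singular values are comparable to each other there.

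This map is $O(\lambda_k)$ on the vectors that $\vartheta'$ sends into $\im\,D\Phi(w)$, which form a subspace of codimension at most one in $H$. So it is $O(\lambda_k)=o(\nu_k)$ on all of $H$. Hence $\vartheta'|_H=D\Phi(w)B$ for an endomorphism $B$ of $H$. For a limit $\iota$ of the $\iota_k$ along the subsequence, $\iota B$ is a nonzero multiple of the injective map $\iota$. So $B$ is a nonzero scalar.

\smallskip
\noindent\emph{Uniqueness.} By connectedness it suffices to treat small $v$. Fix a small $\eps>0$. We claim that $\gamma_kf([0,v])$ has length at most $\lambda_ke^{\eps k}$ for all $k$, once $v$ is small enough. Suppose this holds up to $k-1$. The cocycle $\log(\|\gamma\vartheta'\|/\|\vartheta'\|)$ is continuous on $\Gamma\times M$. Following the words in \eqref{eq:words} letter by letter, we get $\|\gamma_k\hat f\|\le Ce^{\eps k/2}\|\gamma_k\vartheta\|$ on $[0,v]$. The derivative of $\gamma_kf$ there is at most $\|\gamma_k\hat f\|\,\|\gamma_k|_H\|\le C\lambda_ke^{\eps k/2+o(k)}$, which proves the claim.

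On the other hand, for large $k$ the distance from $\gamma_kf(v)$ to the disc parametrised by $\Phi_k$ is multiplied in step $k$ by $\nu_{k+1}/\nu_k$, up to an exponentially small relative error. By \eqref{eq:rates} and the claim, this distance is zero. So $f=\Phi\circ\chi$ near $0$, where $D\chi$ is everywhere a multiple of the inclusion $F\subset H$. Since $\dim F\ge2$, the multiple is constant, and it is $1$ at the origin.
\end{proof}

\subsection{Charts on $\R^n$}

\begin{prop}\label{prop:charts}
For every $\vartheta\in\hat M$ there is a smooth chart $f_\vartheta\colon\R^n\setminus\Sigma\to M$ with $\hat f_\vartheta(0)=\vartheta$ and the following properties.
\begin{enumerate}
\item\label{ch1} The closed set $\Sigma$ misses almost every affine hyperplane.
\item\label{ch2} There is $r>0$ such that for $\|\vartheta\|=1$ the ball $B(0,r)$ misses $\Sigma$, and each derivative of $f_\vartheta$ is bounded on it independently of $\vartheta$.
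\item\label{ch3} Every chart $f$ with $\hat f(0)=\vartheta$ is a restriction of $f_\vartheta$.
\item\label{ch4} If $\vartheta_i\to\vartheta$, then $f_{\vartheta_i}\to f_\vartheta$ in $C^\infty$ on compact subsets of $\R^n\setminus\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:leaves}, the charts on two good hyperplanes agree on their intersection. Together they define $f_\vartheta$ and $\hat f_\vartheta$ almost everywhere, and we extend this to all norms by $\hat f_{s\vartheta}(v)=s\hat f_\vartheta(sv)$. Write $\hat f=\hat f_\vartheta$. For almost all $v,w,w'$, the space $\langle v,w,w'\rangle$ lies in a hyperplane good at $f(0)$, and $\langle w,w'\rangle$ lies in one that is good at $f(v)$. The uniqueness in Lemma \ref{lem:leaves} then gives
\begin{equation}\label{eq:translate}
\hat f(v+\tau w)=\hat f_{\hat f(v)}(\tau w)\qquad\text{for all }\tau\in\R .
\end{equation}
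Call $v$ \emph{regular} if this holds for almost every $w$. The origin and almost every $v$ are regular.

A linear map is determined by its restrictions to two hyperplanes, and we may choose these at random through a given direction $w$. So Lemma \ref{lem:leaves} gives:
\begin{itemize}[leftmargin=0.9cm]
\item[$(*)$] For all $j$ and $\eps$ there is $C$ such that, whenever $\|\vartheta'\|=1$, the curve $\tau\mapsto\hat f_{\vartheta'}(\tau w)$ has $C^j$-norm at most $C$ on $[-1,1]$ for all unit vectors $w$ outside a set of measure $\eps$.
\end{itemize}

\noindent\emph{Step 1: a bound.} Put $\rho=1/\|\hat f\|$ and fix a small $\eps$, depending only on $n$. By \eqref{eq:translate} and $(*)$, at each regular $v$ we have $|\rho(v+\tau w)-\rho(v)|\le C|\tau|$ for $|\tau|\le\rho(v)/C$, in all directions $w$ outside a set of measure $\eps$. Let $v$ be regular with $|v|\le\rho(0)/10C$. Starting from $v_0=0$, choose a regular $v_{i+1}\in B(v,|v_i-v|/2)$ that lies in such a direction as seen both from $v_i$ and from $v$. This is possible as $\eps$ is small. Inductively $|\rho(v_i)-\rho(0)|\le3C|v|$, and $\rho(v_i)\to\rho(v)$. So $\rho$ is comparable to $\rho(0)$ almost everywhere on this ball.

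\smallskip
\noindent\emph{Step 2: smoothness.} Let $\|\vartheta\|=1$ and write $\Delta^m_x$ for the $m$th difference with step $x$. We use an identity familiar from the theory of polynomial functional equations. Sum
\[\sum_{i,j=0}^m(-1)^{i+j}\binom mi\binom mj\hat f(v+ix+jx'+ijx'')\]
in the two possible orders. This expresses $\Delta_x^m\hat f(v)$ as a linear combination of
\[\Delta^m_{x'+ix''}\hat f(v+ix)\quad(0\le i\le m)\qquad\text{and}\qquad\Delta^m_{x+jx''}\hat f(v+jx')\quad(1\le j\le m).\]
Choose $x',x''$ at random in $B(0,|x|)$. In each of these terms the direction of the step, conditioned on the base point, has a density bounded in terms of $m$ and $n$. By $(*)$ with $\eps$ small, some choice makes all of them $O(|x|^m)$. So $|\Delta_x^m\hat f(v)|\le C_m|x|^m$ for almost all $v$ in a fixed ball and almost all small $x$, for every $m$.

Hence $\hat f$, and with it $f$, agrees almost everywhere on a ball $B(0,r)$ with a smooth map whose derivatives are bounded independently of $\vartheta$. This map is a chart by \eqref{eq:translate}. Its lift has the value $\vartheta$ at $0$, because $\hat f$ is continuous on almost every line through $0$.

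\smallskip
\noindent\emph{Step 3: the domain.} Let $\R^n\setminus\Sigma$ be the set of points near which $f$ agrees almost everywhere with a smooth chart. By Step 2 it contains $B(v,r\rho(v))$ for each regular $v$, and so by approximation for each of its points. Thus $\rho\to0$ at $\Sigma$.

Let $v$ be regular and $H$ good at $f(v)$. By uniqueness, our chart agrees with that of Lemma \ref{lem:leaves} on the component of $(v+H)\setminus\Sigma$ containing $v$. The lift of the latter chart is continuous on all of $H$, so $v+H$ misses $\Sigma$. This proves \ref{ch1}, which implies that $\R^n\setminus\Sigma$ is connected. Statement \ref{ch3} follows locally by restricting to good hyperplanes, and globally because $\rho\to0$ at $\Sigma$. Finally, \ref{ch4} follows from \ref{ch2}, \ref{ch3} and the Arzel\`a--Ascoli theorem, applied along chains of balls.
\end{proof}

From now on all charts have the maximal domains given by Proposition \ref{prop:charts}. By \ref{ch1}, the set $\Sigma$ is totally disconnected, and the ends of $\R^n\setminus\Sigma$ correspond to the points of $\Sigma\cup\{\infty\}$. By \ref{ch3}, two charts whose images meet differ by a homothety. In particular, the closed group $\Lambda_f$ of homotheties preserving a chart $f$ acts simply transitively on each fibre of $f$.

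\section{The decomposition and the proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}}\label{sec:global}
Let $\cD\subset M$ be the closed invariant set where $\theta$ has rank $n-1$. We describe $\cD$, then its complement, and finally the smooth structure across $\cD$.

\subsection{Walls}

\begin{lem}\label{lem:walls}
Let $f$ be a chart whose image meets $\cD$. After a translation, $\Sigma=\{0\}$ and $\Lambda_f$ is $\R_{>0}$ or $\R^\times$. The image of $f$ is an embedded $S^{n-1}$ or $\RP^{n-1}$ contained in $\cD$.
\end{lem}

\begin{proof}
\emph{Step 1: the image lies in $\cD$.} We may assume that $\vartheta=\hat f(0)$ is singular of norm one. Let $J=|\det\vartheta'|/\|\vartheta'\|^n$, regarded as a function on $M$. Take a good hyperplane $H$ and $w\in H$, and use the notation of Section \ref{sec:charts}. We have $\gamma_kf(w)=f_{\gamma_k\vartheta}(\gamma_kw)$ and $\|\gamma_k\vartheta\|=\lambda_ke^{k/(n-1)+o(k)}$, so $\|\gamma_k\vartheta\|\,|\gamma_kw|\le\lambda_ke^{o(k)}$. Proposition \ref{prop:charts}\,\ref{ch2} gives $\|\gamma_k\hat f(w)\|\sim\|\gamma_k\vartheta\|$ and
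\[J(\gamma_kf(w))\le\lambda_ke^{o(k)}\le e^{-k/(n-1)+o(k)}.\]
The Jacobian of $\gamma_k$ at $f(w)$ is $\nu_k\lambda_k^{n-1}e^{o(k)}$. So by \eqref{eq:rates} also
\[J(\gamma_kf(w))=J(f(w))\,\nu_k\lambda_k^{-1}e^{-\kappa k+o(k)}\ge J(f(w))\,e^{-c_0k-o(k)}.\]
Hence $J(f(w))=0$ for a dense set of $w$, and $f$ has constant rank $n-1$. So $\Lambda_f$ is one-dimensional. Its identity component consists of translations or of dilations about a point.

\smallskip
\noindent\emph{Step 2: translations do not occur.} For $y\in\cD$ let $\xi(y)=\ker\theta(y)$. Let $\cD_0\subset\cD$ be the union of the images of charts on which $\xi$ is constant. It is closed and invariant, and we must show that it is empty. If not, its suspension carries an ergodic $P$-invariant measure $\mu$. The map $[g,y]\mapsto g\xi(y)$ is $G$-equivariant, so $g\xi(y)=\R e_1$ almost everywhere by \ref{F:rec}. Thus $\mu$ has type $(Q_c)$. Again by \ref{F:rec}, the invariant hyperplane field $\im\,\theta$ is the summand $V$ in the framing of Lemma \ref{lem:types}.

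For typical $[g,y]$ write $e^{-k\omega}g=g_k\gamma_k$. By \eqref{H}, the derivative of $\gamma_k$ at $y$ normal to $\im\,\theta$ is at most $e^{c_0k+o(k)}$. Let $y'\in\cD_0$ be at a small distance $\delta$ from $y$. Apply the letters of the words in \eqref{eq:words} to both points, one at a time. After each letter, slide the second point within the image of its chart so as to remove the displacement along $\im\,\theta$. Sliding does not change $\xi$. As charts are uniformly smooth and $\theta$ is continuous, each step multiplies the distance by at most the normal derivative, times a factor that tends to $1$ with the distance. We obtain points $y_k'$ with
\[\xi(y'_k)=\gamma_k\xi(y')\qquad\text{and}\qquad\dist(y'_k,\gamma_ky)\le C\delta e^{2c_0k}\qquad\text{for }k\le\tfrac1{3c_0}\log\tfrac1\delta .\]
For small $\delta$, some such $k\ge2\log(1/\delta)$ has $g_k$ in a fixed compact set. Then $e^{-k\omega}g\xi(y')=g_k\xi(y_k')$ is close to $\R e_1$, and so $\dist(\xi(y'),\xi(y))=O(e^{-\kappa k})=O(\delta^2)$.

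It follows that $\xi$ maps the set of these typical points $y$ to a set of Hausdorff dimension at most $n/2<n-1$. But that set contains $\R g^{-1}e_1$ for almost every $g$, a contradiction.

\smallskip
So we may assume that $f$ is invariant under the dilations about $0$. The set $\Sigma$ is invariant under them and totally disconnected, and $\Lambda_f$ acts freely on its complement. Hence $\Sigma=\{0\}$, and the remaining claims follow.
\end{proof}

We call these hypersurfaces \emph{walls}. They partition $\cD$. The centre of a chart of a wall is the common point of the lines $v+\ker Df(v)$. So Proposition \ref{prop:charts}\,\ref{ch4} shows that walls passing near a wall $N$ are $C^\infty$-close to $N$ as immersed spheres. In the universal cover $S^{n-1}\times(-1,1)$ of a tubular neighbourhood of $N$ they lift to disjoint graphs. Finitely many such neighbourhoods cover $\cD$. Therefore every component of $M\setminus\cD$ has finitely many ends, each of which is one side of a wall. Moreover, all but finitely many components are \emph{thin}, by which we mean that they are product regions between two graphs.

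\subsection{The open pieces}
Call a chart \emph{centred} if $f\circ\gamma=\gamma\circ f$ for all $\gamma\in\Gamma$.

\begin{lem}\label{lem:pieces}
After passing to a subgroup of finite index, every wall is the image of a centred chart, and every component $O$ of $M\setminus\cD$ is invariant and of one of two kinds.
\begin{enumerate}
\item $O$ is \emph{linear}: it is the image of a centred chart with $\Sigma\subset\{0\}$ and $\Lambda_f\subset\R^\times$.
\item $O$ is \emph{toral}: $\Gamma$ preserves a lattice in $\R^n$, and a chart identifies $O$ with a torus piece without its marked points.
\end{enumerate}
There are finitely many toral components. For walls and linear components, the centred chart is unique up to scaling.
\end{lem}

\begin{proof}
The union of $\cD$ with the two-ended components is invariant and has finitely many connected components. In each of them the walls are ordered like a compact subset of an interval or a circle. A subgroup of finite index preserves these components and their orders, and its action on each ordered set extends, affinely on the gaps, to the circle. Every action of $\Gamma$ on the circle by homeomorphisms has finite image \cite[Theorem 1.5]{DH}. So we may assume that all walls are invariant. Passing to the commutator subgroup kills all homomorphisms to abelian groups at once. So we may assume that the sides of the walls, and hence all components, are invariant too.

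Let $f$ be any chart. If its image is not a wall, then $f$ is a local diffeomorphism onto a component $O$, so $O=(\R^n\setminus\Sigma)/\Lambda_f$ with $\Lambda_f$ discrete. In either case $\gamma f\gamma^{-1}$ has the same image as $f$. Thus $\gamma f=f\tilde\gamma$ for an affine map $\tilde\gamma$ with linear part $s\gamma$, which preserves $\Sigma$ and normalises $\Lambda_f$. Modulo the ratios of $\Lambda_f$, the scalar $s$ is a homomorphism. After passing to the commutator subgroup once more, we may take $s=1$. For a wall, $\tilde\gamma$ fixes $\Sigma=\{0\}$, so $f$ is centred. For a component there are three cases.

Suppose that $\Lambda_f$ contains an element of ratio other than $\pm1$, say with fixed point $0$. By discreteness $\Lambda_f$ contains no translations, so it is abelian and lies in $\R^\times$. Then $\tilde\gamma=\gamma$. As $O$ has finitely many ends, $(\Sigma\setminus0)/\Lambda_f$ is finite. No finite set of lines is $\Gamma$-invariant, so $\Sigma=\{0\}$.

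Otherwise the translations form a subgroup $\Lambda_0$ of index at most two in $\Lambda_f$. It is $\Gamma$-invariant, so it is zero or a lattice. As $O$ has finitely many ends, $\Sigma/\Lambda_0$ is finite. If $\Lambda_0=0$, the maps $\tilde\gamma$ form an affine action, which has a fixed point since $\mathrm H^1(\Gamma;\R^n)=0$. With this point as origin, $f$ is centred, and the finite invariant set $\Sigma$ is contained in $\{0\}$. An involution in $\Lambda_f$ has its fixed point in $\Sigma$, so $O$ is linear.

If $\Lambda_0$ is a lattice, the maps $\tilde\gamma$ form an affine action on $\R^n/\Lambda_0$. In this case $O$ has infinite fundamental group and is not thin, so there are finitely many such components. We pass to the subgroup fixing all the finite sets $\Sigma/\Lambda_0$ pointwise, and then $O$ is toral.

Finally, if $f$ and $f\phi$ are both centred for a homothety $\phi$, then the commutators of $\phi$ with $\Gamma$ are translations in $\Lambda_f$. Outside the toral case they are trivial, so $\phi$ is linear.
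\end{proof}

By a \emph{centre} of a chart we mean, in the toral case, a point of $\Sigma$. In the other cases we mean the unique point at which one must place the origin to make the chart centred. In all cases, moving the origin to a centre gives a centred chart.

Let $\cN\subset M$ be the union of $\cD$, the linear components, and small disjoint punctured balls around the marked points of the toral components. It is open. For $\zeta\in\mathfrak{sl}_n(\R)$ define a vector field $\zeta^\sharp$ on $\cN$ by
\begin{equation}\label{eq:fields}
\zeta^\sharp(f(v))=Df(v)\,\zeta v ,
\end{equation}
where $f$ is the relevant centred chart; for a punctured ball it is centred at the puncture. These fields are smooth off $\cD$, and near $\cD$ they satisfy $\gamma_*\zeta^\sharp=(\gamma\zeta\gamma^{-1})^\sharp$.

\subsection{Smoothness across the walls}
Fix a wall $N$, a centred chart $f_0$ of it, and a point $y_0=f_0(v_0)$.

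\begin{lem}\label{lem:centres}
If $y_i\to y_0$, there are centred charts $f_i$ and points $v_i\to v_0$ with $f_i(v_i)=y_i$, such that $f_i\to f_0$ in $C^\infty$ on compact subsets of $\R^n\setminus0$. On any such subset, \eqref{eq:fields} holds for $f_i$ once $i$ is large.
\end{lem}

\begin{proof}
Proposition \ref{prop:charts}\,\ref{ch4} gives charts $f_i\to f_0$ with $f_i(v_0)=y_i$. We must show that they have centres tending to $0$. For walls we have seen this. Otherwise, fix a small ball $B$ around $0$. For large $i$, the map $f_i|_{\partial B}$ is homotopically nontrivial in a tubular neighbourhood of $N$.

If the image of $f_i$ is a thin component inside this neighbourhood, then the domain of $f_i$ is the complement of its centre. So $\partial B$ encloses the centre. If not, the image is one of the at most two components adjacent to $N$. Then $f_i$ maps any given annulus containing $\partial B$ arbitrarily far into the corresponding end. Such an annulus lies in one of the chosen punctured balls around a point of $\Sigma$, or in the exterior of a large ball around the centre, and we may assume that this region maps into the tubular neighbourhood. So $\partial B$ is nontrivial in it and encloses the relevant centre. This also shows the last claim.
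\end{proof}

\begin{prop}\label{prop:smooth}
The vector fields $\zeta^\sharp$ are smooth on $\cN$.
\end{prop}

\begin{proof}
Choose $g_0$ such that $Ag_0\Gamma$ is compact in $G/\Gamma$ \cite{PR}, and take $v_0=g_0^{-1}e_1$. As $\Gamma$ is minimal on $N$, it suffices to show for each $j$ that the fields are $C^j$ near $y_0$. Fix a large integer $m$.

\smallskip
\noindent\emph{Step 1: one transversal.} Choose $b\in\fa'$ with $b_2,\dots,b_n\ne0$. For $k\in\Z$ write $e^{kb}g_0=g_k\gamma_k$, with $g_k$ bounded and $\gamma_k\in\Gamma\cap g_0^{-1}Ag_0$. The elements $\gamma_k$ fix $y_0$, and the steps $\gamma_{k+1}\gamma_k^{-1}$ lie in a finite set. The vectors $\gamma_kv_0=g_k^{-1}e_1$ stay in a compact subset of $\R^n\setminus0$. So if $f$ is a centred chart close to $f_0$, the whole orbit $\gamma_kf(v_0)=f(\gamma_kv_0)$ stays close to $y_0$.

Up to bounded factors, $\gamma_k$ acts on $T_{y_0}N$ with eigenvalues $e^{kb_2},\dots,e^{kb_n}$. The normal derivative at $y_0$ is a character of $\Gamma\cap g_0^{-1}Ag_0$, so for $\gamma_k$ it is comparable to $e^{k\chi}$ for some $\chi\in\R$. If $\chi\ne0$, the fixed point is uniformly hyperbolic and no other orbit stays close to it. This contradicts Lemma \ref{lem:centres} for points $y_i\notin N$. So $\chi=0$. The centre manifold theorem \cite[Section 5]{HPS} now gives a $C^m$-arc $\alpha$, with $\alpha(0)=y_0$ and transverse to $N$, that contains every point whose orbit stays close enough to $y_0$.

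For small $\tau$, Lemma \ref{lem:centres} gives a centred chart $f$ close to $f_0$ with $\alpha(\tau)=f(sv_0+w)$, where $s$ is close to $1$ and $w\in g_0^{-1}V$ is small. The point $f(sv_0)$ lies on $\alpha$ as well. If $w\ne0$, the chord between these two points would be almost tangent to $N$, which is impossible. So $w=0$. After rescaling we obtain centred charts $f_\tau$ close to $f_0$ with $f_\tau(v_0)=\alpha(\tau)$.

Put $\Psi(v,\tau)=f_\tau(v)$ for $v$ in a ball around $v_0$. By Proposition \ref{prop:charts}\,\ref{ch2}, each $v$-derivative of $\Psi$ is bounded independently of $\tau$. Moreover
\begin{equation}\label{eq:spread}
\Psi(\gamma v_0,\tau)=\gamma\,\alpha(\tau).
\end{equation}

\noindent\emph{Step 2: the points $\gamma v_0$ with $|\gamma|\le C\log(1/\eta)$ are $\eta$-dense near $v_0$.} This is Margulis' thickening argument. Given $v$ near $v_0$, choose $g_v$ near $g_0$ with $g_vv=e_1$. Let $B_\eta$ be the $\eta$-ball in $G$ and $a=e^{s\omega}$ with $s=C\log(1/\eta)$. The point $a^{-1}g_0\Gamma$ stays in a compact set. By exponential mixing \cite{KM1}, $aB_\eta a^{-1}g_0\Gamma$ meets $B_\eta g_v\Gamma$ if $C$ is large. An element of $aB_\eta a^{-1}$ is the product of an element $O(\eta)$-close to $1$ and some $u\in U_1$ of norm $\eta^{-O(1)}$. So $ug_0=g'\gamma$ with $g'$ within $O(\eta)$ of $g_v$. Then $\gamma v_0=g'^{-1}e_1$ is within $O(\eta)$ of $v$, and $\|\gamma\|\le\eta^{-O(1)}$.

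\smallskip
\noindent\emph{Step 3: interpolation.} By \eqref{eq:spread} and Step 2, the map $\Psi$ is continuous. By the chain rule, $\gamma$ has $C^m$-norm at most $C_me^{Cm|\gamma|}$, with $C$ independent of $m$. So there is $C_1$, independent of $m$, such that the $m$th difference of $\Psi$ in $\tau$ with step $x$ is $O(|x|^m\eta^{-C_1m})$ on an $\eta$-dense set of $v$.

This difference has bounded $v$-derivatives of every order $l$. Comparing it with its Taylor polynomials on balls of radius $O(\eta)$ shows that it is $O(|x|^m\eta^{-C_1m}+\eta^l)$ for all $v$ near $v_0$. With $\eta=|x|^{1/(2C_1)}$ and $l$ large, this is $O(|x|^{m/2})$. So the $\tau$-derivatives of $\Psi$ of order less than $m/2$ are bounded, as are all its $v$-derivatives. By the Fourier transform and Sobolev embedding, $\Psi$ is jointly $C^{j+1}$ near $(v_0,0)$ if $m$ is large enough.

The restriction of $\Psi$ to $(v_0+g_0^{-1}V)\times\R$ is a local diffeomorphism at $(v_0,0)$. In these coordinates $\zeta^\sharp$ is $\partial_v\Psi(v,\tau)\,\zeta v$, which is $C^j$.
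\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
An action with finite image falls under (i), so we assume that the image is infinite. We apply the above to the smooth structure of Corollary \ref{cor:H}. By \eqref{eq:basin}, the maps $v\mapsto(v,\tau)$ into a basin are restrictions of centred charts. For $\tau\neq0$ they are at most two-to-one, so they belong to linear components. Hence the basins lie in $\cN$, and there the $\zeta^\sharp$ are the fields of the $G$-action on the model. They are therefore smooth in the original smooth structure too, to which we now return.

Suppose that there is no toral component. Then $\cN=M$. The fields $\zeta^\sharp$ integrate to a smooth action, which on the image of each centred chart is given by $g\cdot f(v)=f(gv)$. So it is an action of $G$ that extends the action of our subgroup of finite index. This is (i).

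Otherwise the subgroup preserves a lattice in $\R^n$, so it is conjugate in $\mathrm{GL}_n(\R)$ to a subgroup of $\SL_n(\Z)$, necessarily of finite index. Enlarge each punctured ball in $\cN$ to all of $\R^n\setminus0$ or $(\R^n\setminus0)/{\pm1}$. The fields extend, and they integrate to a smooth $G$-action by the same formula. The complement of the toral components in $M$ is compact, so the enlarged manifold is a finite union of $G$-pieces. By construction, $M$ is glued from these and from the torus pieces of Lemma \ref{lem:pieces}. This is (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Let $M$ be a homotopy sphere or a homotopy torus with an action of infinite image. We show that $M$ is standard. In the $G$-manifolds constructed above, every $\SO(n)$-orbit is $S^{n-1}$, $\RP^{n-1}$ or an isolated fixed point. By the slice theorem, these manifolds are assembled $\SO(n)$-equivariantly from linear discs, cylinders over $S^{n-1}$ or $\RP^{n-1}$, and twisted interval bundles over $\RP^{n-1}$. The only equivariant diffeomorphisms of $S^{n-1}$ are $\pm\mathrm{id}$.

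In case (i) of Theorem \ref{thm:A}, the group $\pi_1M$ is therefore virtually cyclic, so $M$ is a homotopy sphere. It then consists of two discs glued by $\pm\mathrm{id}$, so it is $S^n$.

In case (ii), cut $M$ along the boundaries of the punctured balls. The cuts are $\pi_1$-injective on both sides, so the fundamental group of each piece injects into $\pi_1M$. Hence $M$ is a homotopy torus and these groups are torsion-free. So all cuts are spheres, and $\pi_1M=\Z^n$ is the free product of the groups of the pieces and a free group. It follows that there is a single torus piece, that it is $T^n$, and that every $G$-piece is simply connected with one end. Each $G$-piece thus contributes a linear disc attached by $\pm\mathrm{id}$, and $M$ is diffeomorphic to $T^n$.
\end{proof}

\end{document}
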